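\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Ex}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\ddd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Image}{Image}

\title{Nonlinear Levi conditions: well-posedness and higher Riemann invariants of non-diagonalisable systems of hydrodynamic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when a quasilinear first order system with Jordan blocks has a well-posed Cauchy problem for smooth data. The coefficients are real analytic and the characteristics are real and of constant multiplicity. The number of components, the space dimension and the Jordan structure are arbitrary. We prove that well-posedness is equivalent to an explicit finite list of differential identities for the coefficients, and also to the existence of a finite prolongation with scalar strictly hyperbolic principal part. If the identities fail, norm inflation occurs near every smooth initial datum, and existence or uniqueness breaks down.

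We then apply this to systems of hydrodynamic type $u_t=A(u)u_x$. Such a system is well-posed exactly when it can be diagonalised by Riemann invariants that are allowed to depend on derivatives of $u$. A well-posed system with one eigenvalue reduces to a single finite-dimensional system of ordinary differential equations. If $A$ is $\gl$-regular, well-posedness forces every multiple eigenvalue to be linearly degenerate.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Foreword}

Bolsinov, Konyaev and Matveev \cite{BKM} used the symmetries and conservation laws of $\gl$-regular Nijenhuis operators to integrate a family of non-diagonalisable systems $u_t=A(u)u_x$. Near generic points with real eigenvalues their procedure accepts smooth initial curves. This is exceptional: in the presence of Jordan blocks, general existence theorems stop at Gevrey data \cite{LO}. Tsarev's hodograph method \cite{Ts} has been carried over to wide classes of non-diagonalisable systems \cite{XF,LPG,AL}. It yields the general solution under a triangularity assumption in \cite{LPG}, and solves the analytic Cauchy problem in \cite{AL}.

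There is a question that comes before any method of integration: \emph{which non-diagonalisable systems can be solved for arbitrary smooth data?} We answer it for all analytic quasilinear systems with real characteristics of constant multiplicity. We assume neither integrability nor a normal form, and allow any number of space variables. The results are the following.

\begin{itemize}
\item Each system has a rational invariant $\theta\in[0,1)$, and it is well-posed if and only if $\theta=0$. This can be decided by a number of differentiations known in advance.
\item If $\theta=0$, the Jordan blocks can be removed: after finitely many differential functions are added to the unknowns, the principal part becomes scalar and strictly hyperbolic.
\item If $\theta>0$, then arbitrarily close to any datum, in the $C^\infty$ topology, there are data whose solutions become arbitrarily large in a fixed $C^K$ norm in arbitrarily short time.
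\item In one space dimension, well-posed systems have a complete set of Riemann invariants of higher order, and in the $\gl$-regular case their Jordan blocks are linearly degenerate.
\end{itemize}

For linear equations of constant multiplicity, the conditions for well-posedness are known as Levi conditions. The scalar case was settled in \cite{MO,FS,Ch}. For linear systems see Matsumoto \cite{Ma}, D'Agnolo and Taglialatela \cite{DT}, and Taglialatela and Vaillant \cite{TV}. For classes of nonlinear equations, sufficient conditions were given by Gourdin \cite{Go} and by Cicognani and Zanghirati \cite{CZ}. The nonlinear instability theorems of M\'etivier \cite{Me} and of Lerner, Nguyen and Texier \cite{LNT} concern eigenvalues that are or become non-real, and rule out H\"older dependence on the data. We know of no earlier necessary and sufficient condition for general quasilinear systems with Jordan blocks.

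Neither direction follows formally from the linear theory. The linearised system loses derivatives and satisfies the Levi conditions only along exact solutions, so the usual iteration is not available. Conversely, a solution map that is merely continuous cannot be linearised.

Several of our tools are borrowed. Regularity is tested by lattices, as in G\'erard--Levelt \cite{GL} and Kashiwara--Oshima \cite{KO}. Its relation to Levi conditions is developed in \cite{DT}, and normal forms over formal symbols are used in \cite{Ma}. The instability proof follows Grenier's scheme of high order approximate solutions \cite{Gr}, with an analytic correction as in \cite{Me}. The main additional steps are the finiteness statement of Lemma~\ref{l:finite}, which needs no constant rank assumption, the nonlinear prolongation of Lemma~\ref{l:prol}, and the estimate of Lemma~\ref{l:linear}.

\subsection{Basic definitions}

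We study the Cauchy problem
\begin{equation}\label{sys}
u_t=\sum_{j=1}^d A_j(u)\,u_{x_j}+b(u),\qquad u(0,x)=\gamma(x),\qquad x\in\T^d=(\R/2\pi\Z)^d .
\end{equation}
Data and solutions take values in the interior $\mathcal U$ of a set $\mathcal K\subset\R^n$ which is a connected finite union of closed cubes. This loses no generality, because the range of a datum is compact and connected. Put $A(u,\xi)=\sum\xi_jA_j(u)$. Throughout the paper we assume that, for $u$ in a neighbourhood of $\mathcal K$,
\begin{quote}
\emph{$A_j$ and $b$ are real analytic, the eigenvalues of $A(u,\xi)$ are real, and the number $r$ of distinct eigenvalues is the same for all $u$ and all $\xi\in\R^d\setminus\{0\}$.}
\end{quote}
The distinct eigenvalues $\lambda_1,\dots,\lambda_r$ are then analytic and have locally constant algebraic multiplicities. Let $\nu$ be the largest multiplicity. The number and sizes of the Jordan blocks may change from point to point. A matrix is \emph{$\gl$-regular} if it has one Jordan block for each eigenvalue.

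We call \eqref{sys} \emph{well-posed} if the following two conditions hold. First, two smooth solutions on an interval $[0,T]$ with the same datum coincide. Second, each $\gamma\in C^\infty(\T^d,\mathcal U)$ has a neighbourhood in which all data have smooth solutions on a common interval $[0,T]$, $T>0$, depending continuously on the data in the $C^\infty$ topologies.

A \emph{differential function} is a polynomial in the spatial derivatives $u^i_\beta$, $|\beta|\ge1$, whose coefficients are germs along $\mathcal K$ of analytic functions of $u$. These functions form an integral domain $\mathcal R$. The \emph{order} $\ord f$ is the largest $|\beta|$ occurring in $f$, and is $0$ if no derivative occurs. The total derivatives $D_1,\dots,D_d$ and $D_t$ are commuting derivations of $\mathcal R$, where $D_t$ is computed by means of \eqref{sys}. Multi-indices always refer to space variables.

The function
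$$
\mu(u;\tau,\xi)=\prod_{\alpha=1}^r\bigl(\tau-\lambda_\alpha(u,\xi)\bigr)
$$
is, for fixed $u$, the square-free part of the polynomial $\det(\tau\,\Id-A(u,\xi))\in\R[\tau,\xi]$. So it is a strictly hyperbolic polynomial of degree $r$, with coefficients analytic in $u$. Writing the coefficients on the left, we set
$$
\Box=\mu(u;D_t,D_1,\dots,D_d),\qquad
o_k=\max_{0\le j\le k}\ \max_i\ \bigl(\ord\Box^ju^i-(r-1)j\bigr).
$$
The operator $\Box$ can raise the order by $r$. The numbers $o_k$ measure by how much it exceeds the rate $r-1$.

\subsection{Main Results: General Theory}

\begin{Theorem}\label{t:theta}
There is a rational number $\theta\in[0,1)$, with denominator at most $\nu$, such that $o_k=\theta k+O(1)$. Moreover, $\theta=0$ if and only if
\begin{equation}\label{levi}
\ord\Box^ku^i\le(r-1)k+\nu-1\qquad\text{for } 1\le i\le n,\quad 1\le k\le\nu^2-\nu+1 .
\end{equation}
\end{Theorem}

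We call \eqref{levi} the \emph{nonlinear Levi conditions}. They are finitely many differential identities for the coefficients of \eqref{sys}. By analyticity, $\theta$ does not change when $\mathcal K$ is replaced by a smaller cube. The next theorem is the central result of the paper.

\begin{Theorem}\label{t:main}
The following statements are equivalent.
\begin{enumerate}
\item System \eqref{sys} is well-posed.
\item Every smooth datum has a smooth solution on some time interval, and for some $K$ any two $C^K$ solutions with the same smooth datum coincide on their common time interval.
\item The nonlinear Levi conditions \eqref{levi} hold.
\item There is a finite list $U=(U^1,\dots,U^M)$ of differential functions, containing $u^1,\dots,u^n$, such that
\begin{equation}\label{prol}
\Box U=G\bigl(D^\beta U:\ |\beta|\le r-1\bigr),
\end{equation}
where $G$ is analytic in $u$ near $\mathcal K$ and polynomial in its other arguments.
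\end{enumerate}
\end{Theorem}

The second statement involves no continuity and no uniformity of the existence time. The fourth describes a device familiar from particular systems. For pressureless gas dynamics, for instance, one adds the velocity gradient to the unknowns. The theorem says that this device succeeds for every well-posed system.

The necessity of \eqref{levi} comes from the following statement about exact solutions.

\begin{Theorem}\label{t:infl}
If $\theta>0$, there is an integer $K$ with the following property. For every $\gamma\in C^\infty(\T^d,\mathcal U)$ there are smooth solutions $u_k$ on $[0,T_k]\times\T^d$, analytic in $x$, such that
$$
T_k\to0,\qquad u_k(0,\cdot)\to\gamma\ \text{ in }C^\infty,\qquad \|u_k(T_k,\cdot)\|_{C^K}\to\infty .
$$
\end{Theorem}

\subsection{Main Results: Applications}

The first application shows how well-posed systems are solved.

\begin{Theorem}\label{t:riem}
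\begin{enumerate}
\item Let $d=1$ and write $\lambda_\alpha(u)=\lambda_\alpha(u,1)$. System \eqref{sys} is well-posed if and only if some finite list $Z$ of differential functions, containing $u^1,\dots,u^n$, satisfies a diagonal system
$$
Z^k_t=\lambda_{\alpha(k)}(u)\,Z^k_x+g^k(Z),
$$
with $g^k$ analytic in $u$ and polynomial in the other components of $Z$.
\item Let $d$ be arbitrary and let $A(u,\xi)$ have a single eigenvalue $v(u)\cdot\xi$. If \eqref{sys} is well-posed, then all its smooth solutions are obtained from one finite-dimensional system
$$
\dot x=-v(u),\qquad \dot U=G(U).
$$
The graph of the solution with datum $\gamma$ is swept out by the $(x,u)$-components of the trajectories with $x(0)=y$, $U(0)=U[\gamma](y)$, $y\in\T^d$.
\end{enumerate}
\end{Theorem}

The second application expresses consequences of \eqref{levi} through the geometry of the operator field.

\begin{Theorem}\label{t:ld}
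Consider a system $u_t=A(u)u_x$ in one space dimension.
\begin{enumerate}
\item Suppose that it is well-posed, and that at some point an eigenvalue $\lambda$ has a single Jordan block, of size at least two. Then $\ddd\lambda$ vanishes on $\Ker(A-\lambda\,\Id)$ at this point; that is, $\lambda$ is linearly degenerate.
\item Suppose that $A$ is $\gl$-regular and $\nu\le2$. Then the system is well-posed if and only if each double eigenvalue $\lambda$ is linearly degenerate and satisfies
$$
\bigl[\Ker(A-\lambda\,\Id),\ \Image(A-\lambda\,\Id)\bigr]\subset\Image(A-\lambda\,\Id).
$$
\end{enumerate}
\end{Theorem}

Linear degeneracy is known for semisimple multiple eigenvalues of conservation laws (Boillat \cite{Bo}), and for Hamiltonian systems of Jordan block type (Vergallo and Ferapontov \cite{VF}). Here it follows from well-posedness alone. In particular, the integrable Jordan block systems of \cite{KK,XF} that are not linearly degenerate are all subject to Theorem~\ref{t:infl}.

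\subsection{Two examples}

\begin{Ex}
Consider a system made of $2\times2$ blocks,
$$
y^i_t=v^i\,y^i_x+p^i\,\eta^i_x,\qquad \eta^i_t=v^i\,\eta^i_x,
$$
where $v^i$ and $p^i$ depend on all the unknowns, the $v^i$ are distinct and $p^i\ne0$. The distribution $\Image(A-v^i\Id)=\Ker\ddd\eta^i$ is integrable and contains the eigenvector $\partial/\partial y^i$. By Theorem~\ref{t:ld}, the system is well-posed if and only if $\partial v^i/\partial y^i=0$ for all $i$. This holds for the soliton gas reductions of \cite{FP}. It also holds for $A=L-(\tr L)\Id$, where $L$ is the Nijenhuis operator with two blocks from the last example of \cite{BKM}.

It fails for the system $y_t=yy_x+\eta_x$, $\eta_t=y\eta_x$ of \cite{KK}. Here $\Box=D_t-yD_x$ and
$$
\Box y=\eta_x,\qquad\Box^2y=y_x\eta_x,\qquad\Box^3y=\eta_x\eta_{xx}+2y_x^2\eta_x .
$$
So \eqref{levi} is first violated at $k=3=\nu^2-\nu+1$.
\end{Ex}

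\begin{Ex}
For larger blocks, linear degeneracy does not suffice even if the Haantjes torsion vanishes. For a constant $c\neq0$ and $w>0$, take
$$
u_t=vu_x,\qquad v_t=vv_x+wu_x,\qquad w_t=vw_x-c\,wv_x .
$$
The matrix is $v\,\Id+wN$, with $N$ a constant nilpotent matrix of rank two. It is $\gl$-regular, linearly degenerate and has zero Haantjes torsion for every $c$. With $\Box=D_t-vD_x$ and $z=wu_x$ we have $\Box v=z$ and $\Box z=(1-c)zv_x$. Induction gives
$$
\Box^{2k+1}v=\bigl((1-c)z\bigr)^kD_x^kz+\text{terms of order at most }k .
$$
Hence the system is ill-posed for $c\ne1$. For $c=1$ it is well-posed, with $U=(u,v,w,z,v_x,z_x)$ and
$$
\Box U=(0,\ z,\ -wv_x,\ 0,\ z_x+v_x^2,\ v_xz_x).
$$
In this case the matrix is Toeplitz in the coordinates $(u,v,-w)$, but its entries do not have the triangular dependence on these coordinates that is assumed in \cite{LPG}.
\end{Ex}

\section{Proofs: General Theory}

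\subsection{Lattices for the linearised system: proof of Theorem \ref{t:theta}}

Let $\Omega$ be the free $\mathcal R$-module with basis $\delta u^i_\beta$, $|\beta|\ge0$, and put $\delta f=\sum(\partial f/\partial u^i_\beta)\,\delta u^i_\beta$. The order of $\omega\in\Omega$ is the largest $|\beta|$ for which some $\delta u^i_\beta$ occurs in $\omega$. Thus $\ord\delta f=\ord f$ for non-constant $f$. The total derivatives act on $\Omega$ by the Leibniz rule and commute with $\delta$. The module $\Omega$ is free, with basis $\delta u^1,\dots,\delta u^n$, over the ring of operators $\mathcal D=\mathcal R[D_1,\dots,D_d]$. We have $D_t\delta u=\ell\,\delta u$, where $\ell$ is the linearisation of the right-hand side of \eqref{sys}. Since the coefficients of $\Box$ depend only on $u$,
\begin{equation}\label{comm}
\ord\bigl(\delta(\Box f)-\Box\,\delta f\bigr)\le0\qquad\text{for all } f\in\mathcal R.
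\end{equation}

We embed $\mathcal D$ in a skew field of symbols. Put $\zeta=(\xi_2/\xi_1,\dots,\xi_d/\xi_1)$. Let $\mathcal A$ be the ring of polynomials in the $u^i_\beta$, $|\beta|\ge1$, whose coefficients are germs along $\mathcal K\times\{0\}$ of analytic functions of $(u,\zeta)$. Let $\KK$ be its field of fractions. A \emph{symbol} is a formal series
$$
P=\sum_{j\in\Z,\ j\le j_0}\frac{g_j}{f^{k_j}}\,\xi_1^j,\qquad f,g_j\in\mathcal A,
$$
with one denominator $f\neq0$, and with $f$ and all $g_j$ defined on one neighbourhood of $\mathcal K\times\{0\}$. Its order is the largest $j$ with $g_j\ne0$. The product is $P\circ Q=\sum_\beta\frac1{\beta!}\,\partial_\xi^\beta P\cdot D^\beta Q$. The inverse of a non-zero symbol is found recursively, dividing only by its leading coefficient. So the symbols form a skew field $\Psi$, which contains $\mathcal D$ through $D_j\mapsto\xi_j$. We write $D_1^a$ for the symbol $\xi_1^a$. The symbols of order $\le0$ form a non-commutative discrete valuation ring $\Psi_0$ with residue field $\KK$.

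Let $V\supset\Omega$ be the left $\Psi$-vector space with basis $\delta u^i$. The order and the actions of $D_t$ and $\Box$ extend to $V$. A \emph{lattice} in a subspace of $V$ is a finitely generated $\Psi_0$-module spanning that subspace. Lattices are free, and any lattice is contained in $D_1^a$ times any other lattice of the same subspace, for large $a$. Put $\Lambda_0=\{v\in V:\ord v\le0\}$. When fractional powers $D_1^a$, $a\in q^{-1}\Z$, are needed, we allow exponents $j\in q^{-1}\Z$ in all these definitions. This extension of scalars does not change orders.

\begin{Lemma}\label{l:split}
There is a $D_t$-invariant splitting $V=\bigoplus V_\alpha$, with $\dim V_\alpha\le\nu$ and $\Lambda_0=\bigoplus(\Lambda_0\cap V_\alpha)$, such that the operator $\nabla$, equal to $D_t-\lambda_\alpha$ on $V_\alpha$, has the following properties on $V_\alpha$:
\begin{gather}
\nabla(Pv)=P\nabla v+P'v,\quad\text{where }\ord P'\le\ord P;\label{leib}\\
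\ord\nabla v\le\ord v+1,\qquad\ord\nabla^\nu v\le\ord v+\nu-1;\label{nilp}\\
\Box=\sum_{i=0}^rb_i\nabla^i,\qquad\ord b_0\le r-1,\quad\ord b_1=r-1,\quad\ord b_i\le r-i.\label{box}
\end{gather}
\end{Lemma}

\begin{proof}
Passing to the basis $S\delta u$ replaces $\ell$ by $S\ell S^{-1}+(D_tS)S^{-1}$. A matrix $S\in GL_n(\KK)$ makes the principal symbol $A$ block diagonal, with one block for each $\lambda_\alpha$. Next, $S=\Id+S_kD_1^{-k}$ with $k\ge1$ adds $[S_k,A]\xi_1^{-k}$ to the term of order $1-k$ and does not change the higher terms. The blocks have disjoint spectra, so a block off-diagonal $S_k$ removes the off-diagonal part of this term. The same linear map is inverted at every step. Hence the product of all these transformations is a matrix of symbols, which has order zero together with its inverse. This gives the splitting.

Formula \eqref{leib} holds with $P'=D_tP+[P,\lambda_\alpha]$. The principal symbol of $\nabla$ on $V_\alpha$ is the corresponding block of $A-\lambda_\alpha\Id$. It is nilpotent, which gives \eqref{nilp}. Finally, substitute $D_t=\nabla+\lambda_\alpha$ in $\Box$ and move $\nabla$ to the right by \eqref{leib}. We get $\ord b_i\le r-i$, and the term of order $r-i$ in $b_i$ is $\partial_\tau^i\mu(u;\lambda_\alpha,\xi)/i!$. It is zero for $i=0$ and non-zero for $i=1$.
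\end{proof}

For $0\ne e\in V_\alpha$, let $\nabla^le=\sum_{i<l}c_i\nabla^ie$ be the first linear relation among $e,\nabla e,\dots$. Here $l\le\nu$ and the $c_i$ have integer orders. Put
$$
\theta(e)=\max\Bigl(0,\ \max_{i<l}\frac{\ord c_i}{l-i}\Bigr).
$$
Fix bases of the lattices $\Lambda_0\cap V_\alpha$, and define $\theta$ as the maximum of $\theta(e)$ over their elements. Let $q$ be the denominator of $\theta$, with $q=1$ if $\theta=0$.

\begin{Lemma}\label{l:lattice}
\begin{enumerate}
\item If $\theta(e)>0$, then $\ord\nabla^ke=\theta(e)k+O(1)$. For every $e$ we have $\theta(e)\le\theta<1$.
\item With exponents in $q^{-1}\Z$, there is a lattice $\Lambda=\bigoplus(\Lambda\cap V_\alpha)$ such that
$$
\Lambda_0\subset\Lambda\subset D_1^{\nu-1}\Lambda_0,\qquad\nabla\Lambda\subset D_1^\theta\Lambda .
$$
\item If $\theta>0$, then $D_1^{-\theta}\nabla$ induces on $\Lambda/D_1^{-1/q}\Lambda$ a $\KK$-linear map which is not nilpotent.
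\end{enumerate}
\end{Lemma}

\begin{proof}
For a rational $a\ge\theta(e)$, let $\Lambda(e,a)$ be the lattice with basis $D_1^{-ia}\nabla^ie$, $0\le i<l$. By \eqref{leib} and the definition of $\theta(e)$, it is invariant under $\Theta=D_1^{-a}\nabla$. Let $\Lambda$ be the sum of the $\Lambda(e,\theta)$ over the fixed basis elements. Then statement 2 follows from \eqref{nilp}.

If $a>0$, then by \eqref{leib} the map $\Theta$ is $\KK$-linear on the reduction of any invariant lattice modulo symbols of negative order. Also, $\Theta^k$ and $D_1^{-ka}\nabla^k$ induce the same map there. For $a=\theta(e)>0$, the map induced on the reduction of $\Lambda(e,a)$ is a companion matrix with non-zero last row. It is not nilpotent, and $e$ is a cyclic vector, so the class of $\Theta^ke$ is never zero. Therefore $\ord\nabla^ke=\theta(e)k+O(1)$. Comparing this with statement 2 and with \eqref{nilp}, we get $\theta(e)\le\theta$ and $\theta(e)<1$.

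If the map in statement 3 were nilpotent, $\nabla^n$ would send $D_1^a\Lambda$ into $D_1^{a+n\theta-1/q}\Lambda$ for all $a\in q^{-1}\Z$. This contradicts statement 1 for an element with $\theta(e)=\theta$.
\end{proof}

We return to integer exponents and put $\Lambda_k=\Lambda_0+\nabla\Lambda_0+\dots+\nabla^k\Lambda_0$ and $\Lambda_{-1}=0$. By \eqref{leib} and \eqref{nilp}, for $k\geq0$ these are lattices compatible with the splitting, and $\Lambda_{k+1}\subset D_1\Lambda_k$.

\begin{Lemma}\label{l:gen}
The lattice $\Lambda_k$ is generated by the elements $D_1^{-(r-1)j}\,\delta(\Box^ju^i)$ with $j\le k$. Hence $o_k$ is the largest order of an element of $\Lambda_k$.
\end{Lemma}

\begin{proof}
The case $k=0$ is clear. The quotient $\Lambda_{k+1}/\Lambda_k$ is a vector space over $\KK$, and $\nabla$ induces a $\Psi_0$-linear surjection $\Lambda_k/\Lambda_{k-1}\to\Lambda_{k+1}/\Lambda_k$. The operator $\mathfrak n=D_1^{-1}\nabla$ preserves each $\Lambda_j$. It induces a linear map of $\Lambda_{k+1}/\Lambda_k$, which is nilpotent by \eqref{nilp}. For $v\in\Lambda_k\cap V_\alpha$, formulas \eqref{leib} and \eqref{box} give
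$$
D_1^{-(r-1)(k+1)}\,\Box\,D_1^{(r-1)k}v\equiv(\bar b_1+\bar b_2\mathfrak n+\dots+\bar b_r\mathfrak n^{r-1})\nabla v\pmod{\Lambda_k},
$$
where $\bar b_i\in\KK$ is the coefficient of $\xi_1^{r-i}$ in $b_i$. The operator in brackets is invertible, because $\bar b_1\ne0$. So the left-hand side also defines a linear surjection $\Lambda_k/\Lambda_{k-1}\to\Lambda_{k+1}/\Lambda_k$. By \eqref{comm}, it sends the generators with $j=k$ to those with $j=k+1$.
\end{proof}

Lemmas \ref{l:lattice} and \ref{l:gen} give $o_k=\theta k+O(1)$. If $\theta=0$, then $\Lambda_k\subset\Lambda$, so $o_k\le\nu-1$ for all $k$. If $\theta>0$, then for some $\alpha$ the chain $\Lambda_k\cap V_\alpha$ does not stabilise, and therefore it increases strictly at every step. The module $(D_1^{\nu-1}\Lambda_0\cap V_\alpha)/(\Lambda_0\cap V_\alpha)$ has length at most $\nu(\nu-1)$. Hence $o_k\ge\nu$ for $k=\nu^2-\nu+1$. Theorem~\ref{t:theta} is proved.

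\subsection{Finite prolongation: proof of sufficiency in Theorem \ref{t:main}}

The lattice $\Lambda$ involves denominators, so it describes the system only at generic jets and generic covectors. We now remove the denominators. For $a,j\in q^{-1}\Z$ with $0\le j\le\nu-1$, put
$$
F^j_a=\{\omega\in\Omega:\ \omega\in D_1^a\Lambda,\ \ \ord\omega\le a+j\}.
$$
An operator of order $k$ in $\mathcal D$ maps $F^j_a$ to $F^j_{a+k}$. The filtration $F^0$ is the filtration by order, and $F^{\nu-1}_a=\Omega\cap D_1^a\Lambda$. Since $r-i+i\theta\le r-1+\theta$ for $i\ge1$, formula \eqref{box} and Lemma~\ref{l:lattice} give
\begin{equation}\label{boxF}
\Box F^j_a\subset F^{j'}_{a+r-1+\theta},\qquad j'=\min(j+1-\theta,\ \nu-1).
\end{equation}

\begin{Lemma}\label{l:finite}
For each $j$ there are finitely many $\omega_i\in F^j_{a_i}$ such that, for every $a$, each $\omega\in F^j_a$ equals $\sum Q_i\omega_i$ with $Q_i\in\mathcal D$ and $\ord Q_i\le a-a_i$.
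\end{Lemma}

\begin{proof}
The filtration is zero for $a<-j$. So it suffices to show that $\operatorname{gr}F^j=\bigoplus_aF^j_a/F^j_{a-1/q}$ is finitely generated over the commutative ring $\mathcal R[\xi]$.

By Frisch's theorem \cite{Fr}, the ring of germs of real analytic functions along a compact semianalytic set is Noetherian. The ring $\mathcal R[\xi]$ is a polynomial ring over such a ring. A matrix over $\mathcal R[\xi]$ involves finitely many variables, so it is defined over a Noetherian subring over which $\mathcal R[\xi]$ is free. Its kernel is therefore finitely generated. A finitely generated torsion-free module embeds in a free module of finite rank. It follows that a surjection from a finitely generated $\mathcal R[\xi]$-module onto a torsion-free one has finitely generated kernel.

We use induction on $j$, starting from $\operatorname{gr}F^0=\mathcal R[\xi]^n$. Put $\eta=1/q$, $F=F^j$ and $\widetilde F=F^{j+\eta}$. Then $F_{a-\eta}\subset\widetilde F_{a-\eta}\subset F_a\subset\widetilde F_a$. With $\mathcal X=\bigoplus\widetilde F_a/F_a$ and $\mathcal Y=\bigoplus F_a/\widetilde F_{a-\eta}$, we get exact sequences of $\mathcal R[\xi]$-modules
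$$
0\to\mathcal X\to\operatorname{gr}F\to\mathcal Y\to0,\qquad 0\to\mathcal Y\to\operatorname{gr}\widetilde F\to\mathcal X\to0 .
$$
The module $\mathcal Y$ is torsion-free. Indeed, if $\omega\in F_a$, $Q\in\mathcal D$ has order exactly $k$ and $Q\omega\in\widetilde F_{a+k-\eta}$, then multiplying by $Q^{-1}\in\Psi$ shows that $\omega\in\widetilde F_{a-\eta}$. By the first sequence, $\mathcal Y$ and $\mathcal X$ are finitely generated. By the second, so is $\operatorname{gr}\widetilde F$.
\end{proof}

The next lemma passes from the linearised system to the nonlinear one. It is the implication $3\Rightarrow4$.

\begin{Lemma}\label{l:prol}
If $\theta=0$, then a prolongation \eqref{prol} exists.
\end{Lemma}

\begin{proof}
Here $q=1$. Let $F=F^{\nu-1}$, with generators $\omega_i\in F_{a_i}$. Give $u_\beta$ and $\delta u_\beta$ the weight $|\beta|$, and let the weight of a product be the sum of the weights. A total derivative raises the weight by at most one. For any integer $s$, the forms $D^\beta\omega_i$ with $|\beta|\le s-a_i$ span $F_s$ over $\mathcal R$. Their weights are at most $s+C$, with $C\geq0$ independent of $s$. Fix $s\ge\max(C,\max_ia_i)$.

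Let $\omega=\sum c_\kappa\cdot\delta u_\kappa$ be one of these forms, and put
$$
w=\sum_{|\kappa|>s}c_\kappa\cdot u_\kappa\in\mathcal R .
$$
For $|\kappa|>s$ the coefficient $c_\kappa$ has weight at most $C$, hence order at most $s$. Therefore $\ord(\delta w-\omega)\le s$. Let $U$ consist of all these functions $w$ and of all $u^i_\kappa$ with $|\kappa|\le s$. Since $F_s$ contains all forms of order $\le s$, the forms $\delta U^k$ span $F_s$ over $\mathcal R$. Let $y_l$ run through the functions $D^\beta U^k$, $|\beta|\le r-1$. Since $s\ge a_i$, the forms $\delta y_l$ span $F_{s+r-1}$. By \eqref{comm} and \eqref{boxF},
\begin{equation}\label{dU}
\delta(\Box U^k)=\sum_lh_l\,\delta y_l,\qquad h_l\in\mathcal R .
\end{equation}

Call a variable $u^i_\kappa$ high if $|\kappa|\ge s+r$. The functions $\Box U^k$ and $y_l$ have weight at most $2s+r$, so they are affine in the high variables. Thus the coefficients of the high $\delta u^i_\kappa$ in $\delta(\Box U^k)$ and in $\delta y_l$ contain no high variables. Compare these coefficients in \eqref{dU} and set the high variables to zero, which turns $h_l$ into some $\bar h_l$. We find that $\Box U^k-\sum\bar h_ly_l$ contains no high variables. Every variable which is not high is one of the $y_l$. This gives \eqref{prol}.
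\end{proof}

We now prove that statement 4 implies statements 1 and 2. Regard \eqref{prol} as a system for an unknown function $U(t,x)$. Its principal part is scalar and strictly hyperbolic. We use the classical theory of such systems \cite[Chapter 5]{Ta}. For smooth Cauchy data there is a smooth local solution. The existence time is locally uniform, the dependence on the data is continuous in $C^\infty$, and uniqueness holds in $C^K$ for large $K$. Moreover, let $\Box$ be a linear strictly hyperbolic operator with smooth coefficients, on a compact time interval. Then there are $t$-dependent norms $|W|_\sigma$, uniformly equivalent to $\sum_{j<r}\|\partial_t^jW\|_{H^{\sigma+r-1-j}}$, such that
\begin{equation}\label{energy}
\tfrac{\ddd}{\ddd t}|W|_\sigma\le C\bigl(|W|_\sigma+\|\Box W\|_{H^\sigma}\bigr).
\end{equation}

A sufficiently differentiable solution of \eqref{sys} gives a solution of \eqref{prol} with Cauchy data $(D_t^jU)[\gamma]$, $j<r$. This proves both uniqueness assertions. Conversely, solve \eqref{prol} on $[0,T]$ with these Cauchy data. We have to show that the component $u$ satisfies \eqref{sys}. For this we use propagation of analyticity. It is a classical phenomenon (see \cite{AM}), and we include the short proof in our case.

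\begin{Lemma}\label{l:anal}
A smooth solution of \eqref{prol} on $[0,T]\times\T^d$ with analytic Cauchy data at $t=0$ has analytic Cauchy data at every $t\in[0,T]$.
\end{Lemma}

\begin{proof}
Fix $\sigma>d/2$ and put $\Phi(t,\rho)=\sum_{1\le|\beta|\le k}\frac{\rho^{|\beta|}}{\beta!}|\partial^\beta U|_\sigma$. The constants below do not depend on $k$. Let $c$ be $G$ or a coefficient of $\Box$, evaluated on the solution. Since $H^\sigma$ is an algebra, the chain rule and Cauchy's inequalities give
$$
\sum_{1\le|\beta|\le k}\frac{\rho^{|\beta|}}{\beta!}\|\partial^\beta c\|_{H^\sigma}\le\sum_{j\ge1}C^{j+1}\Phi^j .
$$
Every term of $\Box$ with a non-constant coefficient contains a space derivative. So, applying \eqref{energy} to $\partial^\beta U$ and using the Leibniz rule, we get $\partial_t\Phi\le C\Phi(1+\partial_\rho\Phi)$ as long as $\Phi$ is small.

Put $B=1+\sup_t\sum_l|\partial_lU|_\sigma$ and $M=3CB$. If the Cauchy data are analytic at $t_0$, then $\Phi(t_0,\rho_0)\le B\rho_0$ for all small $\rho_0$, uniformly in $k$. Along $\rho=\rho_0e^{-M(t-t_0)}$ we have $\frac{\ddd}{\ddd t}\Phi\le C\Phi$ as long as $\Phi\le3B\rho$. Hence $\Phi\le2B\rho$ for $0\le t-t_0\le(\log2)/(C+M)$. This time step does not depend on $t_0$, $\rho_0$ or $k$. Let $k\to\infty$ and repeat the step.
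\end{proof}

Let $\gamma$ be analytic. Let $[0,t_0]$ be the largest interval on which $u$ solves \eqref{sys} and $\partial_t^jU=(D_t^jU)[u]$ for $j<r$; we allow $t_0=0$. By Lemma~\ref{l:anal}, $u(t_0,\cdot)$ is analytic. The Cauchy--Kovalevskaya theorem gives a solution of \eqref{sys} starting from it, and by uniqueness for \eqref{prol} the prolongation of this solution is $U$. Thus $t_0=T$. For smooth $\gamma$, approximate it by trigonometric polynomials and use the continuous dependence for \eqref{prol}. The implications $4\Rightarrow1$ and $4\Rightarrow2$ are proved.

\subsection{Norm inflation: proof of Theorem \ref{t:infl}}

Assume $\theta>0$. Let $\bar u$ be an analytic solution of \eqref{sys} on $\T^d$, defined for small $|t|$. The equation for $w=u-\bar u$ is
\begin{equation}\label{pert}
\mathcal Lw=\mathcal N(w),\qquad\mathcal N(w)=\sum_j\bigl(A_j(\bar u+w)-A_j(\bar u)\bigr)w_{x_j}+\mathcal N_0(t,x,w).
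\end{equation}
Here $\mathcal L=\partial_t-\ell$ is evaluated on $\bar u$, and $\mathcal N_0$ is analytic and $O(|w|^2)$. The proof has three parts: an estimate for $\mathcal L^{-1}$, a growing formal solution of \eqref{pert}, and its correction to an exact solution.

Fix an integer $\sigma>d/2$ and put
$$
\|\varphi\|_\rho=\sum_\beta\frac{\rho^{|\beta|}}{\beta!}\|\partial^\beta\varphi\|_{H^\sigma},\qquad\|\partial\varphi\|_\rho=\sum_l\|\partial_l\varphi\|_\rho=\frac{\ddd}{\ddd\rho}\|\varphi\|_\rho .
$$
We have $\|\varphi_1\varphi_2\|_\rho\le C\|\varphi_1\|_\rho\|\varphi_2\|_\rho$. Given $C_1$, $H\ge1$ and $T>0$, define on $[-T,0]$
\begin{gather*}
\rho(t)=C_1H^{\theta-1}(T-t),\qquad g(t)=e^{-C_1H^\theta(t+T)},\\
\|\varphi\|_X=\sup_tg\|\varphi\|_{\rho(t)}+\int_{-T}^0g\|\partial\varphi\|_{\rho(t)}\,\ddd t,\qquad\|f\|_Y=\int_{-T}^0g\|f\|_{\rho(t)}\,\ddd t .
\end{gather*}

\begin{Lemma}\label{l:linear}
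There are $C_1,C,T_*>0$, depending on $\bar u$, with the following property. For all $H\ge1$ and $T\le T_*$, the problem $\mathcal L\varphi=f$, $\varphi(-T)=0$ has a solution in $C([-T,0];H^\sigma)$, linear in $f$, with $\|\varphi\|_X\le CH^\nu\|f\|_Y$.
\end{Lemma}

\begin{proof}
Collect the generators from Lemma~\ref{l:finite} for all $j$ into one list $\omega_i\in F^{j_i}_{a_i}$. For $j=0$ take $\delta u^1,\dots,\delta u^n$, with $a_i=0$.

First let $\mathcal L\varphi=0$, where $\varphi(t')$ is a trigonometric polynomial for some $t'\in[-T,0]$. By the linear Cauchy--Kovalevskaya theorem, $\varphi$ is analytic in a complex neighbourhood of $[-T_*,0]\times\T^d$ which does not depend on this polynomial. So the series below converge for $\rho\le\rho_*$, where $\rho_*>0$ depends only on $\bar u$. Let $W_i$ be the result of substituting $\bar u$ for $u$ and $\varphi$ for $\delta u$ in $\omega_i$. By \eqref{boxF},
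\begin{equation}\label{LOsys}
\Box W_i=\sum_lQ_{il}W_l,\qquad\ord Q_{il}\le a_i-a_l+r-1+\theta ,
\end{equation}
where the $Q_{il}$ are spatial differential operators with analytic coefficients, and only indices with $j_l\le j_i+1-\theta$ occur.

With $\jb{k}=(1+|k|^2)^{1/2}$, introduce the Fourier multipliers
$$
m_i(k)=\jb{k}^{\sigma-r+1-a_i}\jb{k/H}^{-j_i}.
$$
Uniformly in $H$ we have $|m_i(k)-m_i(k')|\le Cm_i(k')\jb{k'}^{-1}\jb{k-k'}^C$. So multiplication by a smooth function $c$ is bounded in the norm $\|m_i\,\cdot\,\|_{L^2}$, and $[m_i,c]$ gains one derivative. The bounds involve a fixed number of derivatives of $c$ and do not depend on $H$. Then \eqref{energy} gives
\begin{equation}\label{energym}
\tfrac{\ddd}{\ddd t}|m_iW|_0\le C\bigl(|m_iW|_0+\|m_i\Box W\|_{L^2}\bigr).
\end{equation}
For the indices occurring in \eqref{LOsys},
\begin{equation}\label{weights}
m_i\jb{k}^{\ord Q_{il}}\le m_l\jb{k}^{r-1}\,\jb{k}^\theta\jb{k/H}^{1-\theta}\le m_l\jb{k}^{r-1}\bigl(H^\theta+H^{\theta-1}|k|\bigr).
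\end{equation}

Put $E(t,\rho)=\sum_{i,\beta}\frac{\rho^{|\beta|}}{\beta!}|m_i\partial^\beta W_i|_0$ and apply \eqref{energym} to $\partial^\beta W_i$. In $[\Box,\partial^\beta]$ at least one derivative falls on an analytic coefficient, and each term contains a space derivative of $W_i$. So these commutators contribute at most $C\rho\,\partial_\rho E$. The right-hand side of \eqref{LOsys} is estimated by \eqref{weights}. For $\rho\le\rho_*$ we obtain
$$
\partial_tE\le C_0(\rho+H^{\theta-1})\,\partial_\rho E+C_0H^\theta E .
$$
Take $C_1=2C_0+1$, and $T_*$ so small that $2C_1T_*\le\min(1,\rho_*)$. Then $\rho(t)\le\min(H^{\theta-1},\rho_*)$, and along $\rho=\rho(t)$
\begin{equation}\label{decay}
\tfrac{\ddd}{\ddd t}(gE)+H^{\theta-1}g\,\partial_\rho E\le0 .
\end{equation}

The components of $\varphi$ are among the $W_i$, so $\|\varphi\|_\rho\le CE$ and $\|\partial\varphi\|_\rho\le C\partial_\rho E$. In the other direction, $m_i\le H^{\nu-1}\jb{k}^{\sigma-r+1-a_i-j_i}$, and $\partial_t^pW_i$ is obtained from $\varphi$ by a spatial operator of order at most $a_i+j_i+p$ with analytic coefficients. Hence $E\le CH^{\nu-1}\|\varphi\|_\rho$. By \eqref{decay}, the $X$-norm of $\varphi$ over $[t',0]$ is at most $CH^\nu g(t')\|\varphi(t')\|_{\rho(t')}$. Duhamel's formula now proves the lemma for $f$ continuous in $t$ and with finitely many Fourier modes. The general case follows by density.
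\end{proof}

To construct the formal solution, choose bases of the lattices $\Lambda\cap V_\alpha$ and write them as $S\delta u$, where $S$ is an invertible matrix of symbols. By Lemma~\ref{l:lattice},
\begin{equation}\label{normal}
S(\partial_t-\ell)S^{-1}=\bigoplus_\alpha(\partial_t-\lambda_\alpha-M_\alpha),\qquad\ord M_\alpha\le\theta ,
\end{equation}
and for some $\alpha_0$ the coefficient of $\xi_1^\theta$ in $M_{\alpha_0}$ is not nilpotent. Call an analytic datum \emph{generic} if there is a small $\zeta^0$ such that, at $\zeta^0$ and the jet of the datum at $x=0$, the denominators of $S$, $S^{-1}$ and all $M_\alpha$ do not vanish, and the value $M^0$ of this coefficient is not nilpotent. This amounts to the non-vanishing of finitely many non-zero elements of $\mathcal A$. So generic trigonometric polynomials are dense in $C^\infty(\T^d,\mathcal U)$.

From now on $\bar u(0,\cdot)$ is generic. Put $\xi^0=(1,\zeta^0)$ and let $\psi$ be the analytic solution of
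$$
\psi_t=\lambda_{\alpha_0}(\bar u,\psi_x),\qquad\psi(0,x)=\xi^0\cdot x,
$$
for $x\in\R^d$ and small $|t|$. Its derivatives are periodic. We use the variables
$$
t=\eps^\theta s,\qquad x=\eps^{\theta/2}y .
$$
By a \emph{series} we mean a formal Laurent series in $\eps^{1/(2q)}$ whose coefficients are $\mathbb C^n$-valued polynomials in $(s,y)$. Its \emph{valuation} is the lowest exponent of $\eps$ that occurs.

\begin{Lemma}\label{l:formal}
There is a constant $C_2\geq1$, independent of $\bar u$, with the following property. For some $z$ with $\operatorname{Re}z>0$ there are
$$
w_{jl}=e^{i(j-l)\psi/\eps}\,e^{(jz+l\bar z)s-(j+l)\,y\cdot y}\,p_{jl},\qquad j,l\ge0,\quad j+l\ge1,
$$
such that $w_{lj}=\overline{w_{jl}}$ and $\sum a^{j+l}w_{jl}$ solves \eqref{pert} as a formal power series in $a$. Here $p_{jl}$ is a series of valuation at least $-C_2(j+l-1)$, and $p_{10}$ has valuation exactly $0$.
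\end{Lemma}

\begin{proof}
Evaluate the symbols in \eqref{normal} on $\bar u$. A symbol $P$ acts on oscillating functions by the standard expansion \cite{Ho}:
$$
e^{-\psi/h}P(e^{\psi/h}f)=\sum_\beta\frac1{\beta!}(\partial^\beta_\xi P)(t,x,\psi_x/h)\,\partial^\beta_{x'}\Bigl(e^{(\psi(x')-\psi(x)-(x'-x)\cdot\psi_x(x))/h}f(x')\Bigr)\Big|_{x'=x}.
$$
Here the factor $h^{-j}$ is extracted from a homogeneous term of degree $j$. This action respects products of symbols and differentiation in $t$. The result has the form $\sum_{j\ge0}h^{j-\ord P}P_jf$. Each $P_j$ is a differential operator in $x$ of order at most $j$, with coefficients analytic near $(0,0)$, and $P_0$ is the principal symbol at $\psi_x$.

For an integer $k\ge1$, put $h=\eps/(ik)$ and choose a value of $(ik)^{1/q}$. Pass to the variables $(s,y)$ and expand all coefficients in Taylor series. Since $\partial_x=\eps^{-\theta/2}\partial_y$ and $\theta<1$, we obtain Laurent series in $\eps^{1/(2q)}$ whose coefficients are differential operators with polynomial coefficients. By the equation for $\psi$, the leading terms of the blocks in \eqref{normal} are
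$$
\eps^{-\theta}\bigl(\partial_s-(ik)^\theta M^0\bigr)\quad(\alpha=\alpha_0),\qquad\qquad\eps^{-1}ik\,(\lambda_{\alpha_0}-\lambda_\alpha)\bigl(\bar u(0,0),\xi^0\bigr)\quad(\alpha\ne\alpha_0).
$$
For any constants $z'$ and $c$, both are surjective on the space of polynomial vectors multiplied by $e^{z's-c\,y\cdot y}$. We can therefore solve order by order. Thus $\mathcal L$ is surjective on series multiplied by $e^{ik\psi/\eps}e^{z's-c\,y\cdot y}$, and the loss of valuation is at most $C_2-1:=\max(0,\ord S+\ord S^{-1})$. For $k=0$ the same holds, because the leading term of $\mathcal L$ itself is $\eps^{-\theta}\partial_s$.

The real matrix $M^0$ has a non-zero eigenvalue $z_0$, and so also the eigenvalue $\bar z_0$. As the value of $i^{1/q}$ varies, the numbers $i^\theta z_0$ and the conjugates of the numbers $i^\theta\bar z_0$ run through $z_0e^{i\theta(\pi/2+\pi m)}$, $m\in\Z$. Since $0<\theta<1$, one of these has positive real part. So, for a suitable value of $i^{1/q}$, the matrix $i^\theta M^0$ has an eigenvalue $z$ with $\operatorname{Re}z>0$. An eigenvector multiplied by $e^{zs-y\cdot y}$ is annihilated by the leading term of the block $\alpha_0$. Complete it to a formal solution, apply $S^{-1}$ and multiply by a power of $\eps$. This gives $w_{10}$ with $\mathcal Lw_{10}=0$.

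For $j+l\ge2$ we must solve $\mathcal Lw_{jl}=\mathcal N_{jl}$, where $\mathcal N_{jl}$ collects the products of at least two earlier terms whose indices add up to $(j,l)$. Each product contains at most one derivative, so by induction the valuation is at least $-C_2(j+l-2)-1$. For $j\ge l$ use the surjectivity just proved, taking the real part if $j=l$. For $j<l$ use conjugation.
\end{proof}

We can now produce exact solutions. Fix an integer $K_0\ge C_2+\sigma+\nu+4$ and put $K=K_0+1$. These numbers do not depend on $\bar u$. Let an integer $K'$ be given, and set
$$
a=\eps^{K_0},\qquad T=\frac{K'+1}{\operatorname{Re}z}\,\eps^\theta\log\frac1\eps,\qquad H=\frac{H_0}\eps .
$$
Then $\rho(t)$ lies between $c\,\eps\log(1/\eps)$ and $2c\,\eps\log(1/\eps)$, where $c>0$ is proportional to $H_0^{\theta-1}$. Choose the constant $H_0$ so large that $|e^{\pm i\psi/\eps}|\le\eps^{-1}$ on the strip $|\operatorname{Im}x_j|\le3\rho(t)$, $-T\le t\le0$. For small $\eps$ we have
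$$
T\le T_*,\qquad\rho(t)\ge\eps,\qquad g(t)\ge\eps^{M_0},
$$
with $M_0$ independent of $\eps$. By Cauchy's inequalities, $\|f\|_{\rho(t)}$ is at most $C\eps^{-\sigma}$ times the supremum of $|f|$ on the strip.

Consider the term of $a^{j+l}w_{jl}$ that comes from the power $\eps^m$ in $p_{jl}$, and call $(K_0-1)(j+l)+m$ its \emph{height}. Since $s\le0$ and $\operatorname{Re}z>0$, this term is bounded on the strip by $C\eps^{\text{height}}$ times a power of $\log(1/\eps)$. All heights are at least $K_0-1$, and there are finitely many terms below any given height. Heights add under multiplication, and a derivative lowers them by at most one.

Keep the terms of height at most $M_1$, where $M_1$ is large, and let $w$ be the sum of the translates of the result by $2\pi\Z^d$. It is real for real $x$, and periodic. For $|\operatorname{Re}x_j|\le\pi$ the non-trivial translates are $O(\eps^\infty)$, because of the Gaussian factors. The same factors show that replacing the coefficients by their Taylor polynomials at $(0,0)$ of high degree causes an error of arbitrarily high order in $\eps$. So, by Lemma~\ref{l:formal}, the residual $f_0=\mathcal Lw-\mathcal N(w)$ is $O(\eps^{M_1-2})$ on the strip. Taking $M_1$ large enough, we obtain
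\begin{equation}\label{approx}
\|w\|_{\rho(t)}+\|\partial w\|_{\rho(t)}=O(\eps^{\nu+1}),\qquad\|f_0\|_Y=O(\eps^{M_0+K+\nu+1}).
\end{equation}

We look for an exact solution $w+\varphi$ of \eqref{pert} with $\varphi(-T)=0$. Thus $\varphi$ should be a fixed point of
$$
\varphi\mapsto\mathcal L^{-1}\bigl(\mathcal N(w+\varphi)-\mathcal N(w)-f_0\bigr).
$$
For small $\|w_1\|_\rho$ and $\|w_2\|_\rho$, expansion in power series gives
\begin{multline*}
\|\mathcal N(w_1)-\mathcal N(w_2)\|_\rho\le C\bigl(\|w_1\|_\rho+\|w_2\|_\rho\bigr)\|\partial(w_1-w_2)\|_\rho\\
+C\bigl(\|w_1\|_\rho+\|w_2\|_\rho+\|\partial w_1\|_\rho\bigr)\|w_1-w_2\|_\rho .
\end{multline*}
On the ball $\|\varphi\|_X\le\eps^{M_0+K}$ we have $\sup\|\varphi\|_{\rho(t)}+\int\|\partial\varphi\|_{\rho(t)}\,\ddd t\le\eps^K$. By \eqref{approx} and Lemma~\ref{l:linear}, our map has Lipschitz constant $O(H^\nu\eps^{\nu+1})=O(\eps)$ on this ball, and it sends $0$ to an element of norm $O(\eps^{M_0+K+1})$. So it has a fixed point, and $\|\varphi(t)\|_{C^K}\le C\rho^{-K}\|\varphi(t)\|_\rho=O(1)$. The function $u=\bar u+w+\varphi$ takes values in $\mathcal U$ and solves the equation in \eqref{sys}. It is analytic in $x$, and smooth in $t$ by the equation.

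At $t=-T$ each term of $w$ has a factor of modulus at most $|e^{zs}|=\eps^{K'+1}$. Hence $u(-T,\cdot)\to\bar u(0,\cdot)$ in $C^{K'}$ as $\eps\to0$.

Let $p$ be the leading coefficient of $p_{10}$. Choose $s_0\in[-1,0]$ and $y_0\in\R^d$ with $p(s_0,y_0)\ne0$. At $t=\eps^\theta s_0$ and for bounded real $y$,
$$
\partial_{x_1}^Ku=2\eps^{-1}\operatorname{Re}\bigl(i^Ke^{i\psi/\eps}e^{zs_0-y\cdot y}p(s_0,y)\bigr)+o(\eps^{-1}).
$$
As $x_1$ runs through an interval of length $O(\eps)$, the factor $e^{i\psi/\eps}$ takes every value on the unit circle, while $y$ changes by $o(1)$. So $\|u(\eps^\theta s_0,\cdot)\|_{C^K}\ge c'/\eps$ with $c'>0$.

Finally, given $\gamma$, take generic data $\gamma_k\to\gamma$. Apply the construction to $\gamma_k$ with $K'=k$ and sufficiently small $\eps$, and shift the time by $T$. Theorem~\ref{t:infl} is proved.

\subsection{Existence and uniqueness: proof of necessity in Theorem \ref{t:main}}

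Suppose that \eqref{levi} fails, so that $\theta>0$. Theorem~\ref{t:infl} immediately contradicts statement 1.

Suppose that statement 2 holds. We may increase $K$ so that it serves both in that statement and in Theorem~\ref{t:infl}. Let $\mathcal S_m$ be the set of data that have a smooth solution on $[0,1/m]\times\T^d$ with $C^{K+1}$ norm at most $m$, and with values at distance at least $1/m$ from $\partial\mathcal U$. These sets cover the Baire space $C^\infty(\T^d,\mathcal U)$, so the closure of some $\mathcal S_m$ has an interior point $\gamma$. By the Arzel\`a--Ascoli theorem, every datum in this closure has a $C^K$ solution on $[0,1/m]$ of norm at most $m$. Take the solutions $u_k$ of Theorem~\ref{t:infl} for this $\gamma$. By uniqueness, $\|u_k(T_k,\cdot)\|_{C^K}\le m$ for large $k$, which is a contradiction.

Thus $1\Rightarrow3$ and $2\Rightarrow3$. Theorem~\ref{t:main} is proved.

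\section{Proofs: Applications}

\subsection{Higher Riemann invariants: proof of Theorem \ref{t:riem}}

For $r=1$, equation \eqref{prol} reads $U_t-\sum v_j(u)U_{x_j}=G(U)$. This gives the second statement, by the method of characteristics, and also the first statement for $r=1$.

Let $d=1$ and $r\ge2$, and suppose that \eqref{prol} holds. Put $X_\alpha=D_t-\lambda_\alpha(u)D_x$. Let $Z$ consist of the $(t,x)$-derivatives of $U$ of order at most $r-2$, together with
$$
Z_\alpha=\prod_{\alpha'\ne\alpha}X_{\alpha'}\,U,\qquad\alpha=1,\dots,r,
$$
with the factors in any fixed order. The polynomials $\prod_{\alpha'\ne\alpha}(\tau-\lambda_{\alpha'}\xi)$ form a basis of the binary forms of degree $r-1$. So all $(t,x)$-derivatives of $U$ of order at most $r-1$ are functions of $Z$. The expression $X_\alpha Z_\alpha$ differs from $\Box U$ by a function of these derivatives. Applying $X_1$ to any other component of $Z$ also gives such a function. This is the required diagonal system.

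Conversely, the diagonal system implies that $D_t^iD_x^{r-i}Z^k-\lambda_{\alpha(k)}^iD_x^rZ^k$ is a function of the $D_x^jZ$ with $j<r$. Since $\mu(u;\lambda_{\alpha(k)},1)=0$, the list $U=Z$ satisfies \eqref{prol}. Theorem~\ref{t:riem} now follows from Theorem~\ref{t:main}.

\subsection{Linear degeneracy: proof of Theorem \ref{t:ld}}

Let $\lambda$ have a single Jordan block of size $m\ge2$ at the given point. Replace $\mathcal K$ by a small cube around this point. Choose an analytic frame $e_1,\dots,e_n$ adapted to the generalised eigenspaces, with $(A-\lambda\,\Id)e_1=0$ and $(A-\lambda\,\Id)e_{i+1}=e_i$ for $i<m$. Let $\vartheta=(\vartheta^i)$ be the dual coframe and $J$ the matrix of $A$ in this frame. Its first block is $\lambda\,\Id+N$, with $N$ the standard nilpotent Jordan block. Let $\pi$ be the projection onto this block.

Put $p=\vartheta(u_x)$ and $v=\vartheta(\delta u)$, and identify vectors with their columns of components. Then $\vartheta(u_t)=Jp$, and
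$$
\delta p=D_xv+\ddd\vartheta(v,p),\qquad\delta(Jp)=D_tv+\ddd\vartheta(v,Jp).
$$
Hence the linearised system is
$$
D_tv=JD_xv+\ddd J(v)\,p+J\,\ddd\vartheta(v,p)-\ddd\vartheta(v,Jp).
$$
The remaining transformations in the proof of Lemma~\ref{l:split} do not change the diagonal blocks in orders $1$ and $0$. So the corresponding space $V_\alpha$ has a basis, still denoted by $v=(v^1,\dots,v^m)$, in which
\begin{equation}\label{block}
\begin{gathered}
\nabla v=(ND_x+B+\text{terms of negative order})\,v,\\
Be=\ddd\lambda(e)\,\pi p+N\pi\,\ddd\vartheta(e,p)-\pi\,\ddd\vartheta\bigl(e,(J-\lambda\,\Id)p\bigr).
\end{gathered}
\end{equation}

\begin{Lemma}\label{l:trace}
The element $v^1$ generates $V_\alpha$ under $\nabla$. In the relation $\nabla^mv^1=\sum_{j<m}c_j\nabla^jv^1$ we have $\ord c_{m-1-l}\le l$ for $0\le l\le m-1$. For $l\ge1$, the coefficient of $D_x^l$ in $c_{m-1-l}$ is $\tr(N^lB)$.
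\end{Lemma}

\begin{proof}
Put $\tilde v^i=D_x^{1-i}\nabla^{i-1}v^1$. By \eqref{block}, $\tilde v=(\Id+S_1D_x^{-1}+\dots)v$. So $\tilde v$ is a basis, in which the matrix of $\nabla$ is $ND_x+\widetilde B+\dots$ with $\widetilde B=B+[S_1,N]$. In particular, $\tr(N^l\widetilde B)=\tr(N^lB)$. By the definition of $\tilde v$ and \eqref{leib}, this matrix has entries below the diagonal only in its last row. The entry in position $(m,j+1)$ is $D_x^{1-m}c_jD_x^j$, up to a term of order $\le0$ when $j=m-1$. Since $\tr(N^l\widetilde B)=\widetilde B_{m,m-l}$ for $l\geq1$, the lemma follows.
\end{proof}

If the system is well-posed, then $\theta(v^1)\le\theta=0$, so all $c_j$ have order $\le0$. Thus $\tr(N^lB)=0$ for $1\le l\le m-1$, identically in $p$. Substitute $p=e_{l+1}$ and put
$$
\Sigma_l=\sum_{j=1}^{m-l}\ddd\vartheta^{j+l}(e_j,e_l),\qquad\Sigma_m=0 .
$$
By \eqref{block} we get $\ddd\lambda(e_1)+\Sigma_{l+1}-\Sigma_l=0$, that is, $\Sigma_l=(m-l)\,\ddd\lambda(e_1)$. Summing over $l$ gives
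$$
\frac{m(m-1)}2\,\ddd\lambda(e_1)=\sum_{j,l\ge1,\ j+l\le m}\ddd\vartheta^{j+l}(e_j,e_l).
$$
The right-hand side vanishes by skew-symmetry. This proves the first statement.

For the second statement, note that $\theta(e)=0$ on a one-dimensional $V_\alpha$, because $\theta(e)$ is then an integer less than $1$. For $m=2$, Lemma~\ref{l:trace} shows that $\theta(v^1)=0$ if and only if $\tr(NB)=0$. In that case $v^1$ and $\nabla v^1$ generate a $\nabla$-invariant lattice of $V_\alpha$, so $\theta(e)=0$ for all $e\in V_\alpha$ by Lemma~\ref{l:lattice}. Hence $\theta=0$ if and only if, for each double eigenvalue and all $p$,
$$
\tr(NB)=\ddd\lambda(e_1)\,\vartheta^2(p)-\ddd\vartheta^2\bigl(e_1,(A-\lambda\,\Id)p\bigr)=0 .
$$
For $p=e_2$ this is linear degeneracy. Given linear degeneracy, it says that $\vartheta^2([e_1,X])=0$ for every section $X$ of $\Image(A-\lambda\,\Id)=\Ker\vartheta^2$. Theorem~\ref{t:ld} is proved.

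\section{Conclusion}

For analytic quasilinear systems with real characteristics of constant multiplicity there are exactly two possibilities. Either the Jordan blocks disappear after a finite prolongation and the classical hyperbolic theory applies, or solutions are unstable near every initial datum. The finite test \eqref{levi} tells which one occurs. Integrability does not decide this: integrable systems are found on both sides. So the hodograph method for a system with $\theta>0$ cannot be extended to a theory with existence and uniqueness for all smooth data.

Our theorems allow the Jordan structure to change, but they do not cover collisions of eigenvalues or coefficients that are only smooth. For an analytic system in one space dimension with colliding real eigenvalues, conditions \eqref{levi} remain necessary on the open dense set where the multiplicities are locally constant. We do not know what must be added at the collision points. We also expect, but have not proved, that $1/\theta$ is the exact Gevrey threshold of the nonlinear problem.

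\end{document}
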